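\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\NC}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title{Exact multiscaling of cluster aggregation with deposition in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Clusters that diffuse, coagulate and are fed with monomers sustain a cascade
of mass. A one-loop renormalization group calculation predicts that the
$n$-point mass correlations of this cascade violate Kolmogorov scaling. We
obtain their large-mass asymptotics rigorously, for the lattice model itself,
for all $n$, all reaction rates and all dimensions $d=1,2,3,\ldots$. In one
dimension the homogeneity exponent is exactly $n(n+7)/6$, the scaling
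function is universal, and its order of magnitude is found for arbitrary mass
ratios. In two and more dimensions we find the leading term, with its
amplitude and its dependence on every mass, uniformly in the mass ratios. The
main tool is a pair of inequalities that replace a heavy cluster by a single
random walker.
\end{abstract}

\maketitle

The anomalous exponents of a turbulent cascade are easy to define and very
hard to calculate. Even for a passive scalar in a Gaussian flow, the exponents
of general order are known analytically only through expansions around limiting
cases \cite{FGV}. A cascade whose whole spectrum of exponents can be deduced from
its microscopic rules is therefore a useful benchmark for both phenomenology
and perturbation theory.

In this paper we carry out such a deduction for the mass model (MM) studied by
Connaughton, Rajesh and Zaboronski \cite{CRZ1,CRZ2}. Clusters on
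$\mathbb{Z}^d$ jump to each neighboring site at rate $D$. Every pair of
clusters sharing a site merges at rate $2\la$, and the masses add. Monomers of
unit mass arrive at each site at rate $J$. We allow $0<\la\le\infty$, where
$\la=\infty$ means merging on contact, and we consider the steady state
reached from the empty lattice. In the charge model (CM) each monomer also
carries an independent symmetric charge $\pm1$.

Fix sites $x=(x_1,\ldots,x_n)$, which must be distinct if $\la=\infty$. Let
$P_x(m_1,\ldots,m_n)$ be the mean number of ordered $n$-tuples of distinct
clusters in which the $i$th sits at $x_i$ and has mass at least $m_i$. This is
the correlation function $C_n$ of Ref.~\cite{CRZ1} integrated from $m_i$ to
infinity in each variable. The homogeneity exponent $\gamma(n)$ of $C_n$ is
thus read off from $P_x(\Gamma m)\propto\Gamma^{n-\gamma(n)}$ at large
$\Gamma$.

Versions of MM describe river basins \cite{Sch}, forces in bead packs
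\cite{Cop} and directed sandpiles \cite{DR}, and the scaling of the one-point
mass distribution has long been known \cite{Tak,Swi,RM}. For general $n$ the
best available result is the formal expansion in $\ep=2-d$ \cite{CRZ1,CRZ2},
\be
\gamma(n)=\frac{2d+2}{d+2}\,n+\frac{\ep}{d+2}\,\frac{n(n-1)}{2}+O(\ep^2),
\label{CRZ}
\ee
whose first term is the Kolmogorov value. Those papers also obtain
$\gamma(2)=3$ from the constancy of the flux, test $n=3,4$ numerically in
$d=1$, and predict $C_n\propto m^{-3n/2}(\ln m)^{n-n^2/2}$ in $d=2$. The
rigorous results on multiscaling that we know of concern particle positions in
systems without mass or source. They cover coalescing Brownian motions
\cite{MRTZ,TZ}, planar walks \cite{LTZ} and heavy-tailed walks \cite{Yu}, all
with merging on contact. Exact formulas for basins in source-free
one-dimensional systems are given in Ref.~\cite{Sni}. Proving multiscaling for
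aggregation with a source was proposed as a problem in Ref.~\cite{MRTZ}.

We solve this problem as follows. Throughout, $p=n(n-1)/2$,
$a\wedge b=\min(a,b)$, the sign $\sim$ means that a ratio tends to one, and
$\asymp$ that it lies between positive constants. Let $n\ge1$ and
$\la\in(0,\infty]$ be arbitrary. In $d=1$,
\be
\lim_{\Gamma\to\infty}\Gamma^{n(n+1)/6}P_x(\Gamma m)
=\sum_{\sigma}h_\sigma(x)\,
F_n\Big(\frac{Dm_{\sigma(1)}}{J},\ldots,\frac{Dm_{\sigma(n)}}{J}\Big),
\qquad\text{so}\qquad \gamma(n)=\frac{n(n+7)}{6}.
\label{main1}
\ee
The sum is over permutations. The function $F_n$ is positive, continuous and
homogeneous, and does not depend on $x$, $\la$, $D$ or $J$. The weights
$h_\sigma(x)\ge0$ depend only on $x$ and $\la/D$, and their sum is positive.
Moreover, uniformly in all $m_i\ge1$,
\be
P_x(m)\asymp\prod_i m_i^{-1/3}\prod_{i<k}(m_i\wedge m_k)^{-1/3},\qquad d=1.
\label{main1b}
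\ee
In higher dimensions, as $\min_i m_i\to\infty$ with no restriction on the
ratios,
\begin{align}
P_x(m)&\sim h(x)\prod_i\sqrt{\frac{J\ln m_i}{8\pi^2Dm_i}}\;
\prod_{i<k}\frac{2}{\ln(m_i\wedge m_k)},&&d=2,\label{main2}\\
P_x(m)&\sim h(x)\prod_i\sqrt{\frac{J}{\pi m_i}
\Big(\frac1\la+\frac{G_d}{D}\Big)},&&d\ge3.\label{main3}
\end{align}
Here $G_d$ is the value at the origin of the Green function of $-\Delta$, with
$\Delta$ the lattice Laplacian. The factor $h(x)>0$ is a survival amplitude of
$n$ independent walks, defined below, and equals one for $n=1$.

Equation~(\ref{main1}) shows that the truncation of Eq.~(\ref{CRZ}) at first
order is exact at $\ep=1$ for every $n$. In Eqs.~(\ref{main1b}) and
(\ref{main2}) the whole violation of Kolmogorov scaling consists of one factor
for each pair of clusters, set by the lighter of the two.

We begin with an exact representation of the correlation functions. Rescale
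time so that $D=1$. The letters $c,C$ denote positive constants independent of
masses and times. The system is observed at time $0$, and the age of a monomer
is the time since its arrival.

The dynamics can be built as follows. List the monomers in any order. Give
each an independent walk, and give each pair of walks a clock that rings at
rate $2\la$ while they share a site. A monomer follows its own walk until its
clock rings with an earlier-listed monomer that is still on its own walk.
After that it accompanies that monomer. Since rates do not depend on mass, any
subset of monomers chosen without reference to their motion evolves as if the
others were absent. In particular, switching the source on earlier only adds
monomers, and the steady state is the resulting increasing limit.

Now tag one monomer $\alpha_i$ in each of $n$ distinct clusters $c_i$ at the
sites $x_i$. By the Mecke formula \cite{LP}, the mean of a sum over distinct
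points of a Poisson process is an integral over points added to the process.
Listing the added monomers first and reversing their walks in time, we get
\be
\E\sum_{c_1,\ldots,c_n}\ \sum_{\alpha_i\in c_i}g
=J^n\int_{[0,\infty)^n}d^ns\;\E_x[g;\NC_s]
\label{tag}
\ee
for any function $g\ge0$ of the tagged clusters. On the right, $s_i$ is the age
of $\alpha_i$, and the reversed paths $X^i$ are independent walks of durations
$s_i$ started at $x_i$. The event $\NC_s$ is that no clock between two of them
rings. Its probability $S_x(s)$ decreases in each $s_i$. When all $s_i$ equal
$t$ we write $S_x(t)$, and $\NC_s=\{\tau>t\}$.

We next derive the two inequalities on which the paper rests. Let $m_I(c)$ be
the number of monomers in $c$ with age in an interval $I$. Call $f(c)$
increasing if it is a nondecreasing, polynomially bounded function of finitely
many such counts and vanishes when they all vanish. Put
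\[
\langle f_1,\ldots,f_n\rangle_x=\E\sum_{c_1,\ldots,c_n}\prod_if_i(c_i),\qquad
\chi_j^I=1-(1-j/J)^{m_I},\qquad \ell_t=\frac{m_{[t,2t]}}{Jt},
\]
where $0<j\le J$. If monomers are marked independently with probability $j/J$,
then $\rho_jI=\langle\chi_j^I\rangle$ is the density of clusters that hold a
marked monomer with age in $I$. For any increasing $f_2,\ldots,f_n$ we claim
that
\begin{align}
\langle\chi_j^{[3t,\infty)},f_2,\ldots,f_n\rangle_x
&\le\rho_j[t,\infty)\;\langle\ell_t,f_2,\ldots,f_n\rangle_x,\label{U}\\
\langle\chi_j^{[0,t]},f_2,\ldots,f_n\rangle_x
&\ge\rho_j[0,t]\;\langle\ell_t,f_2,\ldots,f_n\rangle_x.\label{L}
\end{align}
Because $\ell_t$ is itself increasing, the inequalities can be applied to each
argument in turn. By Eq.~(\ref{tag}),
$\langle\ell_{t_1},\ldots,\ell_{t_n}\rangle_x$ is the average of $S_x(s)$ over
$s_i\in[t_i,2t_i]$. The upper bound is a relative of the negative correlation
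inequalities of Arratia and of van den Berg and Kesten \cite{Arr,BK}. The
matching lower bound is what yields exact amplitudes.

For the proof, first take a finite torus, switch the source on at a time
$-b<-3t$, and divide each site into $N$ slots, each fed at rate $J/N$. Draw
Poisson arrows $u\to v$ at rate $\la$ between slots of one site and at rate
$1/N$ between slots of adjacent sites. An arrow moves the content of $u$ into
$v$ and merges the two. For $\la=\infty$ take $N=1$.

Choose distinct slots $v_i$ at the sites $x_i$. Let $\xi^i_r$ be the set of
slots at time $-r$ whose content is carried to $v_i$ at time $0$. These are
the disjoint clusters of the dual voter model \cite{Lig}. Given the arrows,
the ages of the monomers in the $v_i$ form independent Poisson processes of
intensities $J|\xi^i_r|\,dr/N$. The conditional mean $Y$ of $f_2\cdots f_n$ is
therefore an increasing functional of $\xi^2,\ldots,\xi^n$. Let $Y_r$ be its
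mean given the arrows in $[-r,0]$. For a fixed past, $Y_r$ increases with the
current sets $\xi^2_r,\ldots,\xi^n_r$.

When $\xi^1$ gains a slot, the other sets can only lose one. When $\xi^1$
loses a slot, they can only gain one. Suppose that a bounded martingale $M_r$,
of finite variation, jumps only when $|\xi^1_r|$ jumps and in the same
direction. Then simultaneous jumps of $M$ and $Y$ have nonpositive product, so
\be
\E[M_rY]=\E[M_rY_r]\quad\text{is nonincreasing in }r.
\label{mart}
\ee

Take first for $M_r$ the conditional mean of $\chi_j^{[3t,b]}$ at $v_1$. For
$r\in[t,2t]$ a union bound gives $M_r\le|\xi^1_r|\,\rho_j[t,b]/N$. By
Eq.~(\ref{mart}), $\E[M_bY]\le\rho_j[t,b]\,\E[|\xi_r^1|Y]/N$. Averaging over
$r\in[t,2t]$ and summing over the slots gives Eq.~(\ref{U}).

Next let $M_r$ be the conditional mean of $\chi_j^{[0,t]}$, and put
$\beta=M_0=\rho_j[0,t]/N$. Adding one slot to $\xi_r^1$ raises $M_r$ by at
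most the probability that this slot holds a marked monomer that arrived in
$[-t,-r]$. That probability is at most $\beta$. Also $|\xi^1_r|$ is a
martingale, because the arrow rates are symmetric. Hence Eq.~(\ref{mart})
applies to $\beta|\xi^1_r|-M_r$, which starts at zero. It gives
$\E[M_tY]\ge\beta\,\E[|\xi^1_r|Y]$ for $r\ge t$, and Eq.~(\ref{L}) follows.

It remains to remove the cutoffs. For finite $\la$ let $N\to\infty$. A hop or
an arrival then hits an occupied slot with probability $O(1/N)$, while a pair
on one site merges at rate $2\la$, so we recover MM. Next enlarge the torus.
The mean number of monomers that reach $x$ from far away within time $b$ tends
to zero, so the clusters at $x$ converge in law. All moments of the mass at a
site stay bounded in both limits, by the Mecke formula and H\"older's
inequality. Finally let $b\to\infty$ and use monotone convergence.

We also need the relaxation time of the one-point function
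$\rho(j)=\rho_j[0,\infty)$. Let $\psi(t)$ be the probability that a monomer of
age $t$ has merged with no younger marked monomer. Counting clusters by their
youngest marked monomer gives $\rho_j[0,t]=j\int_0^t\psi$. The monomer forms an
autonomous system together with those arriving after any given time, so
$\psi(t+s)\le\psi(t)\psi(s)$. Since $\psi(t)<1$ for $t>0$, the time
$T(j)=\rho(j)/j=\int_0^\infty\psi$ is finite. It diverges as $j\to0$, because
then $\psi\to1$. Monotonicity gives $\psi(t)\le T/t$, and
$\int_t^\infty\psi\le\psi(t)T$. Thus
\be
\rho_j[0,t]\ge\rho(j)\,\big(1-T(j)/t\big).
\label{relax}
\ee

We now treat one dimension. The first step is the bound
\be
\rho_J[t,\infty)\le Ct^{-1/2},
\label{decay}
\ee
which follows from the block argument of Bramson and Griffeath \cite{BG}. The
left side is the density $\varrho(t)$ of a source-free system with finite
initial density. Cut the line into blocks of length
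$l=\lceil2/\varrho(t)\rceil$ and pair up the clusters in each block. The pairs
have density at least $\varrho(t)/4$, and each merges within a time $Cl^2$ with
probability at least $1/2$. So $\varrho(t+Cl^2)\le\frac78\varrho(t)$, and
iteration gives Eq.~(\ref{decay}).

The second step is to control $n$ surviving walks. For finite $\la$ they can
cross, and no determinant formula is available. We compare them with Brownian
motions $B$, an idea used for ordered walks by Denisov and Wachtel \cite{DW}.
Let $\tau^B$ be the first Brownian meeting time and
$V(y)=\prod_{i<k}|y_i-y_k|$. Let $V_\sigma$ equal $V$ in the chamber
$y_{\sigma(1)}<\cdots<y_{\sigma(n)}$ and zero elsewhere. It is classical that
$\E_y[V_\sigma(B_t);\tau^B>t]=V_\sigma(y)$ \cite{Gra}. By Lemma~1 of
Ref.~\cite{MRTZ}, the killed transition density within a chamber is
\be
c_n\,t^{-n/2-p}\,V(y)V(z)\,e^{-(|y|^2+|z|^2+2\theta|y||z|)/4t},
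\qquad|\theta|\le1,
\label{KM}
\ee
where $\theta$ depends on $y$, $z$ and $t$.

If $|f(z)|+|\nabla f(z)|\le C(1+|z|)^q$, then for all $y$ and all $t\ge1$
\be
\Big|\E_y\big[f(X_t/\sqrt t);\tau>t\big]-\E_y\big[f(B_t/\sqrt t);\tau^B>t\big]\Big|
\le Ct^{-\delta}\big(1+|y|/\sqrt t\big)^q,\qquad\delta=\tfrac1{24}.
\label{couple}
\ee
Indeed, $X$ and $B$ can be coupled to stay within $t^{1/3}$ of each other on
$[0,t]$, except with probability $O(1/t)$ \cite{KMT}. If $\tau\le t<\tau^B$,
some Brownian pair comes within $2t^{1/3}$ without meeting, which has
probability $O(t^{-1/6})$. If $\tau^B\le t<\tau$, some pair of walks comes
within $2t^{1/3}$. The probability that this first happens in the last
$t^{5/6}$ units of time is $O(t^{-1/12})$. Two walks at distance $z$ survive
for a time $v$ with probability at most $C(1+z)/\sqrt v$, because their
lifetime consists of one passage to contact and a geometric number of
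excursions. An earlier approach is therefore survived with probability
$O(t^{-1/12})$. The Cauchy--Schwarz inequality on these exceptional events
gives Eq.~(\ref{couple}).

We iterate this estimate over scales. Start the walks from $y$ at a time
$r\ge1$, fix $q\ge p+1$, and for $t\ge r$ define
\[
u_\sigma(t)=\E[V_\sigma(X_t);\tau>t],\qquad u=\sum_\sigma u_\sigma,\qquad
w(t)=t^{p/2}\,\E\big[(1+|X_t|/\sqrt t)^q;\tau>t\big].
\]
Note that $u\le Cw$. Let $K$ be large and $Kt\le t'\le K^2t$. Consider the
Brownian quantity
$t'^{p/2}\,\E_z[(1+|B_{t'-t}|/\sqrt{t'})^q;\tau^B>t'-t]$. If
$|z|\le\sqrt{t'}$, Eq.~(\ref{KM}) bounds it by $C_0V(z)$. Otherwise it is at
most $Ct'^{(p-q)/2}|z|^q\le CK^{-1/2}t^{p/2}(|z|/\sqrt t)^q$. Fix $K$ so that
$CK^{-1/2}\le\frac12$. The Markov property and Eq.~(\ref{couple}) then give
\[
|u_\sigma(t')-u_\sigma(t)|\le Ct^{-\delta}w(t),\qquad
w(t')\le C_0u(t)+\big(\tfrac12+Ct^{-\delta}\big)w(t).
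\]
In one step $\max(2C_0u,w)$ grows by a factor of at most $1+Ct^{-\delta}$, and
the product of these factors converges. Every $t\ge Kr$ is reached by such
steps, and for $t\le Kr$ we may ignore the killing. Hence, with $C$
independent of $y$ and $r$,
\be
w(t)\le Cw(r),\qquad
|u_\sigma(t')-u_\sigma(t)|\le Ct^{-\delta}w(r)\quad(t'\ge Kt).
\label{flow}
\ee
Let $w^*$ be defined like $w$, with $|X_t|$ replaced by its running maximum
$X_t^*$, started from any value $X^*_r\ge|y|$. Ignoring the killing during one
step gives $w^*(t')\le\frac12w^*(t)+Cw(t)$ for $K$ large. So also
$w^*(t)\le Cw^*(r)$.

For walks started at $x$, Eq.~(\ref{flow}) shows that
$h_\sigma(x)=\lim_{t\to\infty}u_\sigma(t)$ exists. These are the weights in
Eq.~(\ref{main1}). For bounded Lipschitz $f$,
\be
\lim_{t\to\infty}t^{p/2}\,\E_x[f(X_t/\sqrt t);\tau>t]
=\sum_\sigma h_\sigma(x)\,\nu_\sigma(f),\qquad
\nu_\sigma(dz)=c_nV_\sigma(z)e^{-|z|^2/4}dz.
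\label{endpoint}
\ee
To see this, condition on the position $y$ at time $\eta t$. The error from
Eq.~(\ref{couple}) is $O(t^{p/2-\delta}S_x(\eta t))$, which tends to zero. By
Eq.~(\ref{KM}) the Brownian term is
$\sum_\sigma V_\sigma(y)\nu_\sigma(f)+O(|y|^p(\eta+|y|/\sqrt t))$. By
Eq.~(\ref{flow}) this remainder has mean $O(\sqrt\eta)$ on survival, and we let
$\eta\to0$.

For unequal durations put $\Pi(s)=\prod_{i<k}(1+s_i\wedge s_k)^{-1/2}$. For
each $k$, uniformly in $s$ and $v\ge0$,
\be
\E_x\big[(1+X^*_v/\sqrt{1+v})^k;\NC_s\big]\le C\,\Pi(s),\qquad
S_x(s)\ge c\,\Pi(s).
\label{multi}
\ee
Here $X_v^*$ is the maximum, up to time $v$, of the norm of the walks still
running. For the upper bound, shift time by one and apply
$w^*(t)\le Cw^*(r)$ between consecutive members of $\{0,v,s_1,\ldots,s_n\}$.
Use the exponent $q+k$ before $v$ and $q$ after it. A stretch from $r$ to $t$
with $n'$ walks contributes $(r/t)^{n'(n'-1)/4}$, and these factors multiply
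to $\Pi(s)$.

For the lower bound, call $y$ $(r,\eta)$-spread if $|y|\le\sqrt r/\eta$ and
all its gaps exceed $\eta\sqrt r$. Start from such a $y$ at a large time $r$.
Then Eq.~(\ref{flow}) gives $u(t)\ge\frac12\eta^pr^{p/2}$ for $t\ge Kr$.
Endpoints that are not $(t,\eta')$-spread contribute at most $C\eta'w(t)$ to
$u(t)$. For small $\eta'$, the walks therefore survive and end
$(t,\eta')$-spread with probability at least $c(r/t)^{p/2}$. A spread
configuration can be reached from $x$, and it stays spread when a walk is
removed. By monotonicity we may enlarge the $1+s_i$ by bounded factors so that
they are large and have ratios at least $K$. Chaining the estimate completes
the proof of Eq.~(\ref{multi}). With Eq.~(\ref{endpoint}) it also shows that
$\sum_\sigma h_\sigma(x)>0$.

The third step bounds the mass collected by the tagged walks. Let the untagged
monomers evolve as if the tagged ones were absent. Declare a monomer captured
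at the first ring between its cluster and a tagged walk. Captured monomers do
not alter the law of motion of the others, so on $\NC_s$ this gives the tagged
clusters their correct law. A monomer captured during the last $v$ units of
time must visit $[-X_v^*,X_v^*]$ in that period, and its trajectory is a walk
independent of $X$.

A walk travels a distance $z$ within time $b$ with probability at most
$2e^{-c\min(z^2/b,\,z)}$. Use the Mecke formula, and bound the joint
probability for $k$ monomers by the product of the $k$th roots of their
separate probabilities. Given $X$, the $k$th factorial moment of the number of
captured monomers of age at most $b$ is then at most
\be
\big[CJb\,(X_b^*+\sqrt{kb}+k)\big]^k.
\label{fact}
\ee
By translation invariance, the conditional mean number of these monomers
captured during the last $v$ units of time is at most
$CJb(X_v^*+\sqrt{1+v})$. Call that number $A_{b,v}$. Equation~(\ref{multi})
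now gives
\be
\E_x[m_{[0,b]}(c_i)^k;\NC_s]\le C_k(1+b)^{3k/2}\,\Pi(s),\qquad
\E_x[A_{b,v};\NC_s]\le Cb\sqrt{1+v}\;\Pi(s).
\label{mom}
\ee

We can now prove Eq.~(\ref{main1b}). Let $Z_i=m_{[0,s_i]}(c_i)$ be the rank of
the tagged monomer in its cluster, counted from the youngest. With
$t_i=m_i^{2/3}$,
\[
\one(\text{mass}\ge m_i)\le\big(m_{[0,3t_i]}/m_i\big)^{n+1}+\chi_J^{[3t_i,\infty)}.
\]
Both terms are increasing. By Eqs.~(\ref{U}) and (\ref{decay}) the second may
be replaced by $Ct_i^{-1/2}\ell_{t_i}$. The first is at most
$(n+1)m_i^{-n-1}\sum Z_i^n$, where the sum is over monomers of age at most
$3t_i$. Equations~(\ref{tag}) and (\ref{mom}) and H\"older's inequality yield
\be
P_x(m)\le C\int_{s_i\le3t_i}\Pi(s)\prod_it_i^{-3/2}
\Big(\frac{1+s_i}{t_i}\Big)^{3n/2}ds_i\le C\,\Pi(t)\prod_it_i^{-1/2}.
\label{upper}
\ee
The last step uses $\Pi(s)\le C\,\Pi(t)\prod_i[t_i/(1+s_i)]^{(n-1)/2}$.

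For the converse put $b_i=m_{[3t_i,6t_i]}(c_i)$, with arbitrary $t_i\ge1$, and
$\Theta=\Pi(t)\prod_it_i$. By Eqs.~(\ref{tag}) and (\ref{multi}),
$\langle b_1,\ldots,b_n\rangle_x\ge c\,\Theta$. By Eq.~(\ref{mom}), clusters
with $b_i>t_i^{3/2}/\eta$ contribute at most $C\eta\Theta$. So do clusters
with $b_i<\eta t_i^{3/2}$, because for them
$b_i\le\eta t_i^{3/2}\chi_J^{[3t_i,\infty)}$ and Eqs.~(\ref{U}) and
(\ref{decay}) apply. For small $\eta$, at least $c\,\Theta/2$ therefore comes
from tuples with $\eta\le b_it_i^{-3/2}\le1/\eta$ for all $i$. Hence
$P_x(\eta t_1^{3/2},\ldots,\eta t_n^{3/2})\ge c'\,\Pi(t)\prod_it_i^{-1/2}$.
This and Eq.~(\ref{upper}) are the two halves of Eq.~(\ref{main1b}).

To prove the limit (\ref{main1}), let $g\ge0$ be Lipschitz with compact support
in $(0,\infty)^n$. A cluster has exactly one monomer of each rank up to its
mass. With $s=L^2\hat s$, Eq.~(\ref{tag}) therefore reads
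\be
L^{-3n}\sum_{m\in\mathbb{N}^n}g(m/L^3)\,L^{n+p}P_x(m)
=J^n\int d^n\hat s\;L^p\,\E_x[g(Z/L^3);\NC_s].
\label{rank}
\ee
If $\hat s_i>3K$, then $\chi_J^{[3KL^2,\infty)}(c_i)=1$. Each tuple of
clusters has only $O(L^{3n})$ tuples of ranks in the support of $g$. The proof
of Eq.~(\ref{upper}), with $t_i=KL^2$, thus bounds the contribution of this
region by $CK^{-1/2}$, uniformly in $L$. On the remaining region the integrand
is bounded, by Eq.~(\ref{mom}) and $g(a)\le C\prod_ia_i^n$. So it suffices to
prove convergence for fixed $\hat s\in(0,\infty)^n$.

Take $\eta<\min_i\hat s_i$ and replace $Z$ by the ranks at time $-\eta L^2$.
By the second bound in Eq.~(\ref{mom}), this changes the integrand by
$O(\sqrt\eta)$ for large $L$. By the Markov property it becomes
\be
L^p\,\E_x\big[\varphi_L(X_{\eta L^2}/L);\tau>\eta L^2\big],\qquad
\varphi_L(z)=\E_{Lz}\big[g(Z/L^3);\NC_{s-\eta L^2}\big].
\label{split}
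\ee
The event in $\varphi_L$ is no longer rare. We show by the method of moments
that $\varphi_L(z_L)$ has a limit $\varphi(z)$, independent of $\la$, whenever
$z_L$ tends to a point $z$ with distinct coordinates.

A joint factorial moment of the $Z_i-1$ on this event is an integral over the
arrival points of finitely many extra monomers. Each monomer supplies a factor
$JL^3$. The integrand is the probability that the tagged walks survive and the
extra monomers end in prescribed tagged clusters. In our construction, this
outcome is determined by which clocks between the independent walks ring and
by the order of their first rings.

By the invariance principle, the rescaled first contact times converge jointly
to Brownian meeting times, since Brownian paths cross as soon as they meet.
Those meetings that occur do so at almost surely distinct times. A ring
follows first contact within a time $v$ with probability $1-O(v^{-1/2})$, so
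the delay is $o(L^2)$ in probability. The last conclusion also holds for a
tagged path. Up to a time $\eta'L^2$ before its end, such a path has density
$O(1/L)$ relative to a forward walk summed over starting sites, of which only
$O(L)$ matter. First contacts in the remaining time have probability vanishing
with $\eta'$.

The integrand thus converges to its value for Brownian motions that merge on
contact. The bound behind Eq.~(\ref{fact}) justifies dominated convergence. It
also shows that the limiting moments of order $k$ are at most $(C\sqrt k)^k$,
so they determine the limit law. This proves the claim about $\varphi_L$. The
limit of $Z/L^3$ depends on $J$ only through an overall factor $J$.

By Eq.~(\ref{endpoint}), the expression (\ref{split}) now converges to
$\sum_\sigma h_\sigma(x)\eta^{-p/2}\nu_\sigma(\varphi(\sqrt\eta\,\cdot))$.
Letting $\eta\to0$ and $K\to\infty$, we find that Eq.~(\ref{rank}) converges
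to $\sum_\sigma h_\sigma(x)I_\sigma(g)$, with $I_\sigma$ independent of $x$ and
$\la$. Each $I_\sigma$ exists separately, because for $\la=\infty$ only the
$h_\sigma$ matching the order of $x$ is nonzero. The $I_\sigma$ differ only by
relabeling the variables.

The functions $L^{n+p}P_x(L^3a)$ are monotone in $a$ and locally bounded. Their
weak limit therefore has a monotone density, and they converge to it at its
points of continuity. Replacing $L$ by a multiple of $L$ shows that this
density is homogeneous of degree $-(n+p)/3=-n(n+1)/6$. A monotone homogeneous
function is continuous, and Eq.~(\ref{main1b}) makes it positive. Define $F_n$
as the density of $I_{\rm id}$ at $J=1$. The factor $J^n$ in Eq.~(\ref{rank})
and the factor $J$ in the limit of $Z/L^3$ turn it into $F_n(a/J)$. This
proves Eq.~(\ref{main1}).

It was necessary here to avoid the generating function
\be
\Phi_x(j_1,\ldots,j_n)=\langle\chi_{j_1}^{[0,\infty)},\ldots,\chi_{j_n}^{[0,\infty)}\rangle_x
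=\int P_x(m)\prod_i\mu_ie^{-\mu_im_i}dm_i,\qquad j_i=J(1-e^{-\mu_i}),
\label{Phi}
\ee
which is the correlator $\langle R_{\mu_1}\cdots R_{\mu_n}\rangle$ of
Ref.~\cite{CRZ1}. In Eq.~(\ref{main1b}) the $k$th largest mass carries the
power $-k/3$, which is summable for $k>3$. For equal $\mu_i$ and $n\ge3$ this
gives $\Phi_x\asymp\mu^{n-1}\ln(1/\mu)$, whereas the scaling form of
Ref.~\cite{CRZ1} would give $\mu^{n(n+1)/6}$. In $d=1$ the generating function
is dominated by tuples containing light clusters, although the exponent
$\gamma(n)$ inferred from that scaling form is correct.

In two and more dimensions this difficulty is absent, and our inequalities
determine $\Phi_x$ directly. Let $T_i=T(j_i)$. For a lower bound use
Eqs.~(\ref{L}) and (\ref{relax}) with $t_i=KT_i$. For an upper bound use
$\chi_j^{[0,\infty)}\le(j/J)m_{[0,3t]}+\chi_j^{[3t,\infty)}$ and Eq.~(\ref{U})
with $t_i=\eta T_i$. For any $K>1$ and $\eta>0$ the result is
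\be
\Big(1-\frac1K\Big)^nS_x(2KT_1,\ldots,2KT_n)
\le\frac{\Phi_x(j)}{\prod_i\rho(j_i)}
\le\int S_x(r_1T_1,\ldots,r_nT_n)
\prod_i\Big[\one_{[0,3\eta]}(r_i)+\frac{\one_{[\eta,2\eta]}(r_i)}{\eta}\Big]dr_i.
\label{sandwich}
\ee
Each weight on the right has total mass $1+3\eta$, so the two sides close up
when $S_x$ varies slowly. For $d\ge3$, $S_x(s)$ tends to the probability
$h(x)$ that no clock ever rings. This is positive by transience, since the
walks can first move far apart. For $d=2$ we shall show that
\be
S_x(s)\sim h(x)\prod_{i<k}\frac1{\ln(s_i\wedge s_k)},\qquad\min_is_i\to\infty.
\label{S2}
\ee
The case $\la=\infty$ with equal $s_i$ is due to Cox, Merle and Perkins
\cite{CMP}. For the general case we use a product trial function, a device
found in Ref.~\cite{Gau}.

Let $a$ be the lattice potential kernel, normalized by $\Delta a=4\pi\delta_0$
and shifted so that $a(0)=4\pi/\la$. Then $a(z)=\ln|z|^2+O(1)$ at large $z$,
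and its gradients are $O(1/(1+|z|))$ \cite{LL}. Put
$W(y)=\prod_{i<k}a(y_i-y_k)$, $t_y=3+\max_{i,k}|y_i-y_k|^2$ and
$\Lambda_y=\ln t_y$. The generator of the killed walks is
$\mathcal H=\sum_i\Delta_i-2\la\sum_{i<k}\one(y_i=y_k)$, read as a Dirichlet
condition if $\la=\infty$. In $\mathcal HW$ the terms with a single gradient of
$a$ cancel the killing exactly. What remains obeys
\[
|\mathcal HW(y)|\le C\Lambda_y^{p-2}\sum_{i,k,l\ \rm distinct}
\frac1{(1+|y_i-y_k|)(1+|y_i-y_l|)}.
\]
After free motion for a time $t/2$ from any start, the sum has mean at most
$C/(1+t)$, as one sees by conditioning on walk $i$. The walks make more than
$C(t+t_y)$ jumps only with exponentially small probability. So
$u(t)=\E_y[W(X_t);\tau>t]$ satisfies
\be
|u'(t)|\le C\,\frac{\ln^{p-2}(t+t_y)}{1+t}\,S_y(t/2)+Ce^{-ct}.
\label{du}
\ee

Call a configuration $t$-regular if all its squared distances lie within a
factor $\ln^{2p+2}t$ of $t$. For $t\ge t_y$, the free configuration $X_t$ fails
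to be $t$-regular with probability $O(\ln^{-2p-2}t)$. By Cauchy--Schwarz,
\be
u(t)=(1+o(1))\,S_y(t)\ln^pt+o(1)
\label{uS}
\ee
as $t\to\infty$, uniformly in $y$ with $t_y\le t$. The integral of
Eq.~(\ref{du}) up to $2t_y$ is $O(\Lambda_y^{p-1})$. At later times
Eq.~(\ref{uS}) turns it into $|u'(t)|\le C(1+u(t/2))/(t\ln^2t)$. Gronwall's
inequality gives $u\le C\Lambda_y^p$, and then
$\int_0^\infty|u'|\le C\Lambda_y^{p-1}$. The limit
\[
h(y)=\lim_{t\to\infty}u(t)=W(y)+O(\Lambda_y^{p-1})
\]
therefore exists. This is the product form anticipated in Ref.~\cite{LTZ}. For
$n=2$ we have $\mathcal HW=0$, so $h=W$ exactly. The limit is positive for
$r$-regular $y$ with $r$ large. It is then positive for every $x$, since such a
$y$ can be reached from $x$.

The same estimates give two facts, both uniform in $t\ge0$:
\[
S_y(t)\le C\Big(\frac{\Lambda_y}{\ln(t+t_y)}\Big)^p\ \ \text{for all }y,\qquad
S_y(t)\sim\Big(\frac{\ln r}{\ln(r+t)}\Big)^p\ \ \text{for $r$-regular }y,\ r\to\infty.
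\]
The second follows from Eq.~(\ref{uS}) when $t\ge r\ln^{2p+3}r$. For smaller
$t$ both of its sides tend to one, by monotonicity.

Now order the durations as $s_1\le\cdots\le s_n$ and argue by induction on
$l$. Survival to $s_1$ has probability $\sim h(x)\ln^{-p}s_1$. Between $s_l$
and $s_{l+1}$ there remain $p'=\binom{n-l}{2}$ pairs. On $s_l$-regular
configurations the survival probability is multiplied by
$(1+o(1))(\ln s_l/\ln s_{l+1})^{p'}$. By the first fact and Cauchy--Schwarz,
irregular configurations contribute at most $C\ln^{-p-1}s_l$ times this
factor. That is negligible, because survival to $s_l$ has probability at least
$c\ln^{-p}s_l$. Multiplying the factors proves Eq.~(\ref{S2}). Discarding the
walks of bounded duration also gives
$S_x(s)\le C\prod_{i<k}1/\ln(2+s_i\wedge s_k)$ for all $s$.

This last bound justifies dominated convergence in Eq.~(\ref{sandwich}). Let
all $j_i\to0$, and then let $K\to\infty$ and $\eta\to0$. For every $d\ge2$ we
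obtain
\be
\Phi_x(j)\sim S_x(T_1,\ldots,T_n)\prod_i\rho(j_i),\qquad\max_ij_i\to0.
\label{factor}
\ee

Constancy of the flux now fixes $\rho(j)$. Marked clusters are created by the
source and lost by merging with one another, and
$\partial_t\rho_j[0,t]=j\psi(t)\to0$. Thus $j=\la\,\Phi_{(0,0)}(j,j)$ for finite
$\la$. For $\la=\infty$ the balance reads
$j(1-\rho)=2d\,\Phi_{(0,e)}(j,j)$, with $e$ a unit vector. Define
$\kappa(t)=\la S_{(0,0)}(t)$ in the first case and $2d\,S_{(0,e)}(t)$ in the
second. By Eq.~(\ref{factor}), $\rho\le C/(T\kappa(T))\to0$ and
$j\sim\kappa(T)\rho^2$.

In $d=2$, $h=W$ gives $\kappa(t)\sim4\pi/\ln t$ for every $\la$. Since
$\rho=jT$, it follows that $\ln T\sim\frac12\ln(1/j)$. In $d\ge3$,
decomposition at the last ring gives $1-h(0,0)=\la G_d\,h(0,0)$, so that
$1/\kappa(\infty)=1/\la+G_d$. For $\la=\infty$ this is the usual formula for
the escape probability. Hence
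\be
\rho(j)\sim\sqrt{\frac{j\ln(1/j)}{8\pi}}\quad(d=2),\qquad
\rho(j)\sim\sqrt{j\,(1/\la+G_d)}\quad(d\ge3).
\label{rho}
\ee

To return to masses, take any sequence with $\min_im_i\to\infty$. By
Eqs.~(\ref{Phi}), (\ref{factor}) and (\ref{rho}), the Laplace transform of
\[
(z_1,\ldots,z_n)\mapsto
P_x(z_1m_1,\ldots,z_nm_n)\big/\Phi_x(J/m_1,\ldots,J/m_n)
\]
tends to $\prod_i\mu_i^{-1/2}$, which is the transform of
$\prod_i(\pi z_i)^{-1/2}$. The continuity theorem for Laplace transforms gives
vague convergence, and monotonicity makes it pointwise. At $z_i=1$ it says that
$P_x(m)\sim\pi^{-n/2}\Phi_x(J/m_1,\ldots,J/m_n)$. Inserting Eqs.~(\ref{S2}),
(\ref{factor}) and (\ref{rho}) and restoring $D$ proves Eqs.~(\ref{main2}) and
(\ref{main3}).

The results for CM follow from those for MM. Given the masses, the charges are
independent sums of random signs. Let $P_x^{CM}(Q)$ count the tuples whose
charges have modulus at least $Q_i$, and let the $Q_i$ grow at fixed ratios.
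On masses above $\eta Q_i^2$ we apply the central limit theorem. A smaller mass
$m_i$ carries such a charge with probability at most $2e^{-Q_i^2/2m_i}$. By
Eqs.~(\ref{main1b}) and (\ref{sandwich}), $P_x(m)/P_x(Q_1^2,\ldots,Q_n^2)$ grows
at most as a power of the ratios $Q_i^2/m_i$. The small masses therefore drop
out as $\eta\to0$. With independent standard normal variables $\zeta_i$,
\be
P^{CM}_x(Q)\sim\E\,P_x\big(Q_1^2/\zeta_1^2,\ldots,Q_n^2/\zeta_n^2\big).
\ee
In $d=1$ this gives $\gamma^{CM}(n)=n(n+4)/3$ exactly. For $d\ge2$ the right
side is asymptotic to $(2/\pi)^{n/2}P_x(Q_1^2,\ldots,Q_n^2)$.

In summary, we have derived the large-mass behavior of all local correlation
functions of MM and CM from the lattice dynamics, with no small parameter. In
one dimension the first-order exponents are exact to all orders $n$, and the
reaction rate enters the limit only through the weights $h_\sigma$. In two
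dimensions the predicted power of the logarithm is the equal-mass case of an
explicit product formula. Above two dimensions mean field scaling holds with
an explicitly renormalized reaction rate. Our statements concern cumulative
distributions, and hence mass windows of fixed relative width. They do not
resolve individual integer masses, give $F_n$ in closed form, or address the
formal continuation to noninteger $d$.

\begin{thebibliography}{99}
\bibitem{FGV} G. Falkovich, K. Gaw\c{e}dzki and M. Vergassola, Rev. Mod. Phys. {\bf 73}, 913 (2001).
\bibitem{CRZ1} C. Connaughton, R. Rajesh and O. Zaboronski, Phys. Rev. Lett. {\bf 94}, 194503 (2005); cond-mat/0410114.
\bibitem{CRZ2} C. Connaughton, R. Rajesh and O. Zaboronski, Physica D {\bf 222}, 97 (2006); cond-mat/0510389.
\bibitem{Sch} A. E. Scheidegger, Bull. Int. Assoc. Sci. Hydrol. {\bf 12}, 15 (1967).
\bibitem{Cop} S. N. Coppersmith {\it et al.}, Phys. Rev. E {\bf 53}, 4673 (1996).
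\bibitem{DR} D. Dhar and R. Ramaswamy, Phys. Rev. Lett. {\bf 63}, 1659 (1989).
\bibitem{Tak} H. Takayasu, Phys. Rev. Lett. {\bf 63}, 2563 (1989).
\bibitem{Swi} M. R. Swift {\it et al.}, Phys. Rev. Lett. {\bf 79}, 3278 (1997).
\bibitem{RM} R. Rajesh and S. N. Majumdar, Phys. Rev. E {\bf 62}, 3186 (2000).
\bibitem{MRTZ} R. Munasinghe, R. Rajesh, R. Tribe and O. Zaboronski, Commun. Math. Phys. {\bf 268}, 717 (2006); math/0512179.
\bibitem{TZ} R. Tribe and O. Zaboronski, Electron. J. Probab. {\bf 16}, 2080 (2011).
\bibitem{LTZ} J. Lukins, R. Tribe and O. Zaboronski, J. Appl. Probab. {\bf 55}, 1158 (2018); arXiv:1707.06250.
\bibitem{Yu} J. Yu, arXiv:2505.05000.
\bibitem{Sni} P. \'Sniady, arXiv:2602.20043 and arXiv:2602.22885.
\bibitem{LP} G. Last and M. Penrose, {\it Lectures on the Poisson Process} (Cambridge University Press, 2017), Chap.~4.
\bibitem{Arr} R. Arratia, Ann. Probab. {\bf 9}, 909 (1981).
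\bibitem{BK} J. van den Berg and H. Kesten, Ann. Probab. {\bf 28}, 303 (2000); and in {\it In and Out of Equilibrium} (Birkh\"auser, 2002), p.~1.
\bibitem{Lig} T. M. Liggett, {\it Interacting Particle Systems} (Springer, 1985), Chap.~V.
\bibitem{BG} M. Bramson and D. Griffeath, Z. Wahrsch. Verw. Gebiete {\bf 53}, 183 (1980).
\bibitem{DW} D. Denisov and V. Wachtel, Electron. J. Probab. {\bf 15}, 292 (2010).
\bibitem{Gra} D. J. Grabiner, Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 35}, 177 (1999).
\bibitem{KMT} J. Koml\'os, P. Major and G. Tusn\'ady, Z. Wahrsch. Verw. Gebiete {\bf 32}, 111 (1975); {\bf 34}, 33 (1976).
\bibitem{CMP} J. T. Cox, M. Merle and E. Perkins, Electron. J. Probab. {\bf 15}, 1190 (2010), Proposition~1.3.
\bibitem{Gau} A. Gaudilli\`ere, Stochastic Process. Appl. {\bf 119}, 775 (2009).
\bibitem{LL} G. F. Lawler and V. Limic, {\it Random Walk: A Modern Introduction} (Cambridge University Press, 2010), Sec.~4.4.
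\end{thebibliography}

\end{document}
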